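\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\z}{\zeta}
\newcommand{\bR}{\mathbb R}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Imp}{\mathrm{Im}\,\pi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pf}{{\bf Proof:} }
\newcommand{\epf}{\qed\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[ ]{The Nirenberg problem and Kazdan-Warner obstructions of higher order}
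\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for the solvability of the Nirenberg problem on $S^2$. The Kazdan-Warner identity belongs to a larger family of identities, each involving a vector field and finitely many points of the sphere. We prove that a positive function $K$, non-degenerate in the sense of Chang-Yang, fails to be the Gauss curvature of a conformal metric if and only if one of these identities, given by a polynomial vector field, has a positive integrand. For general vector fields, the number of points needed is locally bounded by a fixed power of the inverse distance from $K$ to the set of curvature functions, and no fixed number suffices.

A limiting form of the condition characterizes the curvature functions among all smooth functions, of any sign and with any critical set.
\end{abstract}

\maketitle

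\section{Introduction}

The Nirenberg problem asks for a description of the Gauss curvatures $K$ of the metrics $g=e^{2u}g_{+1}$ conformal to the unit round metric on $S^2\subset\bR^3$. Equivalently, one seeks the smooth functions $K$ for which
\be\label{u}
1-\D u=Ke^{2u}
\ee
has a solution. Following Anderson \cite{A}, we write $\pi(u)=K$, so that the object to be determined is the image $\Imp$ of the curvature map.

Many sufficient conditions are known, beginning with Moser's theorem on even functions \cite{M} and the work of Chang-Yang \cite{CY1}, \cite{CY2}, Han \cite{H} and Chang-Liu \cite{CLiu}. For positive $K$ the natural setting is the open and dense class of non-degenerate functions
$$\cN=\{K\in C^\infty(S^2): K>0,\ \ |\nabla K|+|\D K|>0\}.$$
Chang-Gursky-Yang \cite{CGY} proved that $\pi$ is proper over $\cN$ and computed its degree. Anderson \cite{A} made the map $\pi$ the basis of a global study of the problem. In his picture the region of degree zero is divided by a wall into an existence region and a non-existence region, and the degree says nothing about the position of this wall.

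Far less is known about necessary conditions. The basic one is the identity of Kazdan-Warner \cite{KW1}, extended by Bourguignon-Ezin \cite{BE}:
\be\label{kw}
\int_{S^2}Y(K)\,dv_g=0
\ee
for every conformal vector field $Y$. Thus $Y(K)$ must change sign or vanish identically. This condition is not sufficient, as shown by Chen-Li \cite{CL1} and Han-Li \cite{HL}. A further obstruction of Chen-Li \cite{CL2}, together with the existence theorem of Xu-Yang \cite{XY}, settles the non-degenerate rotationally symmetric case. Other examples of non-existence come from blow-up analysis, as in Struwe \cite{St}. For general $K$ no necessary and sufficient condition has been available; see \cite{CE} for a recent account, and \cite{Pl} for computer-assisted existence proofs.

In this paper we show that the Kazdan-Warner condition does become sufficient once it is allowed to involve several points at a time.

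\medskip

Suppose first that $K>0$, and put $k=\log K$. For an arbitrary vector field $\xi$ on $S^2$ and points $x\neq y$, let
\be\label{W}
W_\xi(x,y)=(\dv\xi+\xi k)(x)+(\dv\xi+\xi k)(y)-4\,\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.
\ee
Here $\xi k$ is the derivative of $k$ along $\xi$, and the dot product and norm are those of $\bR^3$. If $u$ solves \eqref{u} and $\mu=\frac1{4\pi}K\,dv_g$, then $\iint W_\xi\,d\mu\,d\mu=0$. When $\xi$ is conformal, the terms of \eqref{W} which do not contain $k$ cancel, and one recovers \eqref{kw}.

The vector field may also depend on further points. A {\it field of order} $N\ge2$ is a bounded Borel map $z\mapsto\xi(\cdot\,;z)$ from $(S^2)^{N-2}$ to the space of $C^1$ vector fields. It is {\it polynomial} if $\xi(x;z)$ is the restriction of a polynomial map $(\bR^3)^{N-1}\to\bR^3$. Let $F_N$ be the space of configurations $X=(x_1,\dots,x_N)$ of distinct points of $S^2$, and set
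\be\label{Q}
Q_\xi(X)=\frac1{N!}\sum_{\tau\in S_N}W_{\xi(\cdot\,;\,x_{\tau(3)},\dots,x_{\tau(N)})}(x_{\tau(1)},x_{\tau(2)}).
\ee
Every solution of \eqref{u} then satisfies the Kazdan-Warner identity of order $N$,
\be\label{kwN}
\int_{F_N}Q_\xi\,d\mu^{N}=0 .
\ee
For a polynomial field, $Q_\xi$ has the form $\sum_i\Xi_i(X)\cdot\nabla\log K(x_i)+R(X)$, where the $\Xi_i$ are polynomials, $R$ is a rational function, and neither depends on $K$. Finally, let $V(X)>0$ be the mean of $|x_i-x_j|^2$ over all pairs $i\ne j$. The main result is the following.

\begin{theorem}\label{t1}
For $K\in\cN$ the following are equivalent.
\begin{itemize}
\item[(i)] $K$ is not the Gauss curvature of a metric conformal to $g_{+1}$.
\item[(ii)] There is a field $\xi$ of some order $N$ such that $Q_\xi\ge0$ on $F_N$ and $Q_\xi$ is not zero almost everywhere.
\item[(iii)] There is a polynomial field $\xi$ of some order $N$ such that $Q_\xi\ge V$ on $F_N$.
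\end{itemize}
\end{theorem}

In other words, $K\in\cN$ is a curvature function if and only if every $Q_\xi$ with $\xi$ polynomial changes sign or vanishes identically. Each instance of non-existence in $\cN$ is explained by a single pointwise inequality, linear in $\log K$, on a finite product of spheres.

We call a field as in (ii) an {\it obstruction} for $K$. The next result bounds its order. Let $d(K)$ be the $C^2$ distance from $K$ to $\Imp$. It is positive for $K\in\cN\setminus\Imp$.

\begin{theorem}\label{t2}
Every $K_*\in\cN$ has a $C^3$ neighborhood $\cV$ and a constant $C$ such that each $K\in\cV\setminus\Imp$ has an obstruction of order at most $C\,d(K)^{-10}$.
\end{theorem}

So if $K\in\cV$ passes the tests of order $N$, it lies within $C'N^{-1/10}$ of a curvature function. The exponent is certainly not optimal, but some growth of the order is unavoidable.

\begin{theorem}\label{t3}
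For every $N$ there is a non-empty open set of functions $K\in\cN$ which are not in $\Imp$ and have no obstruction of order at most $N$.
\end{theorem}

The insufficiency of \eqref{kw} thus persists at every finite order.

\medskip

For $K$ of arbitrary sign we use the area measure in place of the curvature measure. This leads to a kernel which is linear in $K$:
\be\label{W'}
W'_\xi(x,y)=K(y)\dv\xi(x)+K(x)\dv\xi(y)-4\,\frac{(K(y)\xi(x)-K(x)\xi(y))\cdot(x-y)}{|x-y|^2}.
\ee
Define $Q'_\xi$ from $W'_\xi$ as in \eqref{Q}. For $N\ge 3$ let $G(X)$ be the mean of $K(x_i)|x_j-x_l|^2$ over all triples of distinct indices.

\begin{theorem}\label{t4}
Let $K$ be any smooth function on $S^2$. Then $K\notin\Imp$ if and only if, for every $\delta>0$, there is a polynomial field $\xi$ of some order $N\ge3$ such that
$$Q'_\xi\ge G-\delta\ \ \text{on}\ F_N.$$
\end{theorem}

These conditions quantify over vector fields and are not closed formulas in $K$. Also, we obtain a single obstruction of finite order only for $K\in\cN$; for other $K$, Theorem \ref{t4} requires a sequence of fields. On the other hand, low orders can be used by hand. In Section 6 we derive the obstruction of Chen-Li from an identity of order two, and exhibit positive functions which satisfy the condition \eqref{kw} but have an obstruction of order two.

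\medskip

Several of the ideas come from elsewhere. The symmetrization which makes \eqref{W} bounded is that of Delort \cite{D} for the Euler equations and of Senba-Suzuki \cite{SS} for chemotaxis. The relation between \eqref{u} and systems of many points is familiar from the statistical mechanics of vortices, cf.~\cite{CLMP}, \cite{Ki}, \cite{CK}. The principle that a positive polynomial function of a measure acquires a positive kernel when enough variables are added underlies P\'olya's theorem \cite{Po} and the finite de Finetti theorem \cite{DF}; certificates of this kind are common in optimization, cf.~\cite{La}.

That principle requires strict positivity, which fails here because the conformal group is not compact. The Dirac mass at any critical point of $K$ satisfies all of the identities in a weak sense. There are accordingly two main steps. We first show that Dirac masses are the only spurious solutions. We then construct, near each of them, a function $Q_\xi$ which is positive and vanishes to exactly second order. The construction uses a cubic holomorphic vector field to remove the trace-free part of the Hessian of $K$, and the infinite second moment of a bubble to absorb all errors far from the critical point. This is where the condition $\D K\ne0$ enters.

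\medskip

The paper is organized as follows. Section 2 derives the identities and classifies their weak solutions. Section 3 treats concentration at a critical point. Theorems \ref{t1} and \ref{t4} are proved in Section 4, and Theorems \ref{t2} and \ref{t3} in Section 5. Section 6 discusses obstructions of order two.

\section{Identities and weak solutions}

To treat \eqref{W} and \eqref{W'} together, write $K=\s e^k$ with $\s,k$ smooth. The two cases of interest are $(\s,k)=(1,\log K)$ and $(\s,k)=(K,0)$. Put
$$a_\xi=\dv\xi+\xi k,\qquad H_\xi(x,y)=\frac{(\s(y)\xi(x)-\s(x)\xi(y))\cdot(x-y)}{|x-y|^2},$$
$$W_\xi(x,y)=\s(y)a_\xi(x)+\s(x)a_\xi(y)-4H_\xi(x,y).$$
Then $|W_\xi|\le C\|\xi\|_{C^1}$. The round area form is denoted by $dv$, and $B_r(p)=\{x\in S^2:|x-p|<r\}$.

\begin{lemma}\label{id}
Let $u$ be a real or complex valued solution of \eqref{u}, and let $\nu=e^{k+2u}dv$. Then $\iint W_\xi\,d\nu\,d\nu=0$ for every Lipschitz vector field $\xi$. Hence $\int Q_\xi\,d\nu^N=0$ for every field of order $N$.
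\end{lemma}

\pf We have $\int\s\,d\nu=4\pi$, and Green's formula gives
$$u(x)=c-\frac1{2\pi}\int\log|x-y|\,\s(y)\,d\nu(y).$$
By the divergence theorem,
$$\int a_\xi\,d\nu=-2\int\xi u\,d\nu=\frac1\pi\iint\s(y)\,\frac{\xi(x)\cdot(x-y)}{|x-y|^2}\,d\nu\,d\nu.$$
Multiply by $\int\s\,d\nu=4\pi$ and symmetrize in $x,y$. The last statement follows from Fubini's theorem. \epf

We will often use the conformal fields
$$Y_p(x)=p-(p\cdot x)x,\qquad \dv Y_p=-2\,p\cdot x,\qquad |Y_p(x)|\le|x-p|.$$
When $\s=1$ one computes $H_{Y_p}=-\frac12(p\cdot x+p\cdot y)$, so that
\be\label{conf}
W_{Y_p}(x,y)=p\cdot\nabla k(x)+p\cdot\nabla k(y).
\ee

Let $\cP$ be the compact space of probability measures on $S^2$, with the weak topology, and put $S(\nu)=\int\s\,d\nu$. The kernel $W_\xi$ is in general discontinuous along the diagonal. Let $\underline W_\xi$ be its lower semicontinuous extension to $S^2\times S^2$, defined on the diagonal by the lower limit. We call $\nu\in\cP$ a {\it weak solution} if
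\be\label{weak}
\iint\underline W_\xi\,d\nu\,d\nu\le0\quad\text{for all smooth vector fields }\xi.
\ee
The regularity of weak solutions rests on the following estimate.

\begin{lemma}\label{mor}
Fix $r_0>0$ and a smooth function $\chi:S^2\to[0,1]$. For $\e\in(0,1)$ and $p$ with $\chi=1$ on $B_{r_0}(p)$, let
$$\rho(x)=(|x-p|^2+\e^2)^{1/2},\qquad\xi=-\chi\rho^{-3/2}Y_p.$$
Suppose $\nu\in\cP$ satisfies $\nu(B_r(x))\le\beta$ for all $x$ within distance $r\in(0,1)$ of $\supp\chi$, and put $I=\int\rho^{-3/2}d\nu$. Then
$$\int a_\xi\,d\nu\ge\tfrac12I-C_0I^{1/3},\qquad\iint_{x\ne y}|H_\xi|\,d\nu\,d\nu\le C_0\beta I+C_0r^{-1}I^{1/3},$$
where $C_0$ depends only on $r_0$, $\chi$ and the $C^1$ norms of $\s$ and $k$.
\end{lemma}

\pf We have $|\xi|\le\rho^{-1/2}$ and $|\nabla\xi|\le C\rho^{-3/2}$. On $B_{r_0}(p)$,
$$\dv\xi=2(p\cdot x)\rho^{-3/2}-\tfrac32|Y_p|^2\rho^{-7/2}\ge\tfrac12\rho^{-3/2}-\rho^{1/2}.$$
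Elsewhere $r_0\le\rho\le3$. Hence $a_\xi\ge\frac12\rho^{-3/2}-C\rho^{-1/2}$ everywhere. Since $\int\rho^{-1/2}d\nu\le I^{1/3}$, the first estimate follows.

For the second, suppose $\rho(x)\le\rho(y)$. If $|x-y|\le\rho(x)/4$, the gradient bound gives $|H_\xi(x,y)|\le C\rho(x)^{-3/2}$. Otherwise the bound on $|\xi|$ gives the same inequality. If $|x-y|\ge r$, one also has $|H_\xi|\le Cr^{-1}\rho(x)^{-1/2}$. Finally $H_\xi=0$ unless $x$ or $y$ lies in $\supp\chi$. Now integrate separately over $|x-y|<r$ and $|x-y|\ge r$. \epf

\begin{proposition}\label{reg}
A weak solution $\nu$ with $S(\nu)>0$ is either a Dirac mass or a multiple of $e^{k+2u}dv$ for a smooth solution $u$ of \eqref{u}.
\end{proposition}

\pf Write $S=S(\nu)$. Suppose first that $p$ is an atom of mass $m$. Let $\xi_r=-\varphi(|x-p|/r)Y_p$, where $\varphi$ is a cutoff function equal to $1$ near $0$. These fields are bounded in $C^1$. As $r\to0$, the kernel $\underline W_{\pm\xi_r}(x,y)$ tends to $0$ if $x,y\ne p$, and to $\pm2\s(y)$ if $x=p\ne y$. At $(p,p)$ the kernel $W_{\xi_r}$ extends continuously with value $0$, because $a_{\xi_r}\to2$ and $H_{\xi_r}\to\s(p)$ there. By dominated convergence, \eqref{weak} gives $\pm4m(S-m\s(p))\le0$. Thus
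\be\label{atom}
m\,\s(p)=S.
\ee
In particular there are only finitely many atoms. Let $\Omega$ be their complement, a connected open set.

If $\xi$ is supported in $\Omega$, the diagonal does not contribute to \eqref{weak}. Using $\pm\xi$, we get
\be\label{weak2}
S\int a_\xi\,d\nu=2\iint_{x\ne y}H_\xi\,d\nu\,d\nu.
\ee
Apply this to the field of Lemma \ref{mor}, with $\chi$ supported in $\Omega$. As $\nu$ has no atoms near $\supp\chi$, we can make $\beta$ as small as we like by choosing $r$ small. It follows that $I$ is bounded independently of $\e$ and $p$. Hence $\int|x-p|^{-3/2}d\nu(x)$ is locally bounded for $p\in\Omega$, and
$$u(x)=-\frac2S\int\log|x-y|\,\s(y)\,d\nu(y)$$
is $C^1$ on $\Omega$. The symmetrization in \eqref{weak2} can now be undone, which gives
$$\int\big(\dv\xi+\xi(k+2u)\big)\,d\nu=0$$
for all $C^1$ fields $\xi$ with compact support in $\Omega$. Replacing $\xi$ by $e^{-k-2u}\xi$, we see that $e^{-k-2u}\nu$ annihilates all divergences. So $\nu=c\,e^{k+2u}dv$ on $\Omega$, for a constant $c\ge0$.

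If there are no atoms, then $c>0$ and $1-\D u=(4\pi c/S)Ke^{2u}$. After adding a constant, $u$ is a solution of \eqref{u}, smooth by elliptic regularity.

If $p$ is an atom, then $\s>0$ near $p$ by \eqref{atom}, and $u\ge-2\log|x-p|-C$ near $p$. So $e^{2u}$ is not integrable and $c=0$. Thus $\nu$ is purely atomic, and summing \eqref{atom} shows that there is exactly one atom. \epf

We now pass from measures to configurations. A {\it kernel of order} $n$ is a bounded Borel function $T$ on $F_n$. For $X\in F_N$, $N\ge n$, let $\av T_X$ be the mean of $T$ over all ordered $n$-tuples of distinct points of $X$, and let $\mu_X=\frac1N\sum\delta_{x_i}$. If $P$ is a kernel of order $m$, extended to $(S^2)^m$ as a bounded function, then
\be\label{samp}
\av P_X=\int P\,d\mu_X^m+O(N^{-1}),\qquad
\av{T\otimes P}_X=\av T_X\av P_X+O(N^{-1})\av{|T|}_X .
\ee
The constants depend only on $n$, $m$ and $\sup|P|$. The first estimate holds because the tuples with a repetition have proportion $O(N^{-1})$. For the second, fix the $n$-tuple and note that deleting its points from $X$ changes the mean of $P$ by $O(N^{-1})$.

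A field $\xi$ of order $n$ may be regarded as a field of any order $N\ge n$ by adding idle parameters, and \eqref{Q} then becomes $\av{Q_\xi}_X$. The product $(\xi\otimes P)(x;z,z')=\xi(x;z)P(z')$ is a field of order $n+m$, and
\be\label{prod}
\av{Q_{\xi\otimes P}}_X=\av{Q_\xi\otimes P}_X.
\ee

\begin{lemma}\label{nonsol}
If $\nu\in\cP$ is not a weak solution and $M>0$, there are a polynomial vector field $\xi$ and a neighborhood $\cO$ of $\nu$ such that $\av{W_\xi}_X\ge M$ whenever $\mu_X\in\cO$ and $N$ is large.
\end{lemma}

\pf Polynomial vector fields are $C^1$ dense, so after scaling there is one with $\iint\underline W_\xi\,d\nu\,d\nu>M+1$. The integral is lower semicontinuous on $\cP$, so this inequality holds on a neighborhood of $\nu$. Now use \eqref{samp}. \epf

\section{Concentration at a critical point}

In this section $K>0$, $\s=1$ and $k=\log K$. For $n$ points let
$$v=\sum_{i<j}|x_i-x_j|^2,\qquad\text{so that}\quad\av v_X=\tbinom n2V(X).$$
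A polynomial field $\xi$ is called {\it tame} if $|Q_\xi|\le Cv$, and if replacing $k$ by another function $k'$ changes $Q_\xi$ by at most $C\|k-k'\|_{C^2}\,v$. Sums of tame fields are tame, and so are their products with polynomials.

\begin{proposition}\label{loc}
Let $q$ be a critical point of $K$ with $\D K(q)\ne0$. There are a tame field $\xi$ of order $3$ and a neighborhood $\cO$ of $\delta_q$ in $\cP$ such that $\av{Q_\xi}_X\ge V(X)$ whenever $\mu_X\in\cO$.
\end{proposition}

\pf We look for $\xi$ in the form
\be\label{ans}
\xi(x;z)=sY_z(x)+\eta(x;z),\qquad\eta(x;z)=\sum_{|\alpha|=3}(x-z)^\alpha\eta_\alpha(x,z),
\ee
where $s\in\bR$ and the $\eta_\alpha$ are smooth and tangent to $S^2$ at $x$. Any smooth field $\eta$ which vanishes to third order along $x=z$ can be written in this way. By \eqref{conf},
\be\label{3Q}
3Q_\xi=\sum\big[sE(x,y)+W_{\eta(\cdot\,;z)}(x,y)\big],\qquad E(x,y)=y\cdot\nabla k(x)+x\cdot\nabla k(y),
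\ee
where the sum runs over the three choices of $z$ among the three points. If $\gamma$ is a unit speed geodesic of length $\ell$ from $x$ to $y$, then
\be\label{E}
E(x,y)=-\sin\ell\,\big[(k\circ\gamma)'(\ell)-(k\circ\gamma)'(0)\big].
\ee
In particular $|E|\le C\|k\|_{C^2}|x-y|^2$. Also
\be\label{eta}
|W_{\eta(\cdot\,;z)}(x,y)|\le C\max_\alpha\|\eta_\alpha\|_{C^1}\,v.
\ee
It follows that $|Q_\xi|\le Cv$, and that $\xi$ is tame if the $\eta_\alpha$ are polynomial. We first construct a smooth $\xi$.

\smallskip
{\it Step 1: three points near $q$.} Let $\z$ be a stereographic coordinate, and write $g_{+1}=e^{2f}|d\z|^2$. Then $|x-y|^2=e^{f(x)+f(y)}|\z_x-\z_y|^2$. Regard a vector field $\eta$ as a complex valued function of $\z$. Since $H_\eta$ is the derivative of $\log|x-y|$ when both points move along $\eta$, the terms containing $f$ cancel in \eqref{W}, and
\be\label{plane}
W_\eta(x,y)=\eta k(x)+\eta k(y)+2\,\mathrm{Re}\Big[\partial_\z\eta(x)+\partial_\z\eta(y)-2\,\frac{\eta(x)-\eta(y)}{\z_x-\z_y}\Big].
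\ee
So $W_\eta$ extends continuously across the diagonal wherever $\eta$ is holomorphic. For $\eta=c(\z-\z_z)^3$ the bracket equals $c(\z_x-\z_y)^2$.

Choose $\z$ with $\z_q=0$ and $f(q)=0$. For some complex number $b$,
$$\nabla^2k(q)(w,w)=\tfrac12\D k(q)|w|^2+\mathrm{Re}(bw^2),$$
and $\D k(q)=\D K(q)/K(q)\ne0$. Let $s=-2/\D k(q)$ and
$$\eta(x;z)=\tfrac12sb\,\chi(x)\chi(z)(\z_x-\z_z)^3,$$
where $\chi$ is a cutoff function supported in the chart and equal to $1$ near $q$. Put $w=\z_x-\z_y$. As all three points tend to $q$, \eqref{E} and \eqref{plane} give
$$sE(x,y)=|w|^2-s\,\mathrm{Re}(bw^2)+o(v),\qquad W_{\eta(\cdot\,;z)}(x,y)=s\,\mathrm{Re}(bw^2)+o(v).$$
Therefore
\be\label{near}
3Q_\xi=(1+o(1))\,v .
\ee

{\it Step 2: two points near $q$.} For every $z$, the field $\eta(\cdot\,;z)$ is holomorphic on a fixed neighborhood of $q$. Hence $Q_\xi$ extends continuously to a neighborhood of each triple $(x,q,q)$ with $x\ne q$. Let $h(x)=3Q_\xi(x,q,q)$. By \eqref{near}, $h(x)=(2+o(1))|x-q|^2$ near $q$. We now modify $\eta$ so that $h$ becomes positive on all of $S^2\setminus\{q\}$.

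Let $m(x)=K(x)|x-q|^{-4}$. Then $h>0$ on a punctured disc $B$ about $q$, and
\be\label{div}
\int_B h\,m\,dv=+\infty.
\ee
Choose a smooth $h_1\ge0$ with compact support in $S^2\setminus\{q\}$ such that $h+h_1>0$. By \eqref{div}, there is a smooth $h_2$ with compact support in $B$ such that $0\le h_2\le h/2$ on $B$ and $\int h_2m\,dv=\int h_1m\,dv$. Then $h+h_1-h_2>0$ on $S^2\setminus\{q\}$. Since $(h_1-h_2)m$ has integral zero and $S^2\setminus\{q\}$ is connected, there is a smooth vector field $\omega$ with compact support in $S^2\setminus\{q\}$ such that
$$2\dv(m\omega)=(h_1-h_2)\,m.$$
By \eqref{W}, this says that $2W_\omega(x,q)=h_1(x)-h_2(x)$.

Add $\chi_1(z)\omega(x)$ to $\eta$, where $\chi_1=1$ near $q$ and $\supp\chi_1\cap\supp\omega=\emptyset$. The new term vanishes near $x=z$, so \eqref{ans} still holds. It does not affect \eqref{near} or the continuity of $Q_\xi$ near $(x,q,q)$, and it replaces $h$ by $h+h_1-h_2>0$.

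Choose $r_1$ such that $Q_\xi\ge v/6$ when all three points lie in $B_{r_1}(q)$. By compactness, $Q_\xi$ has a positive lower bound when one point lies outside $B_{r_1}(q)$ and the other two are close enough to $q$. Hence there are $r,c>0$ such that
\be\label{two}
Q_\xi\ge cv\quad\text{whenever at least two of the three points lie in }B_r(q).
\ee

{\it Step 3: averaging.} For $\beta\le\frac12$ let $\cO=\{\mu:\mu(B_{r/2}(q))>1-\beta\}$. Suppose $\mu_X\in\cO$, and let $\theta\le\beta$ be the proportion of points of $X$ outside $B_r(q)$. The triples not covered by \eqref{two} have proportion at most $3\theta^2$. The pairs with one point outside $B_r(q)$ and one in $B_{r/2}(q)$ show that $V(X)\ge\theta r^2/4$. Therefore
$$\av{Q_\xi}_X\ge3cV(X)-C\theta^2\ge(3c-4C\beta r^{-2})V(X)\ge2cV(X),$$
if $\beta$ is small.

Finally, approximate the $\eta_\alpha$ in $C^1$ by polynomial tangent fields. By \eqref{eta} we still have $\av{Q_\xi}_X\ge cV(X)$, and it remains to divide $\xi$ by $c$. \epf

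\section{The image of $\pi$}

The local obstructions of Sections 2 and 3 are combined by a partition of unity on $\cP$. The point is that the error can be made small relative to the kernels themselves.

\begin{lemma}\label{patch}
Let $\theta_1,\dots,\theta_l$ be continuous functions on $\cP$, let $\xi_1,\dots,\xi_l$ be polynomial fields, and let $\e>0$. There are polynomials $P_j$ such that the field $\xi=\sum\xi_j\otimes P_j$ satisfies
$$\Big|\av{Q_\xi}_X-\sum_j\theta_j(\mu_X)\av{Q_{\xi_j}}_X\Big|\le\e\sum_j\av{|Q_{\xi_j}|}_X$$
for all $X\in F_N$ and all large $N$.
\end{lemma}

\pf The functions $\mu\mapsto\int P\,d\mu^m$, with $P$ a polynomial in $m$ points and $m$ arbitrary, form a unital algebra which separates the points of $\cP$. By the Stone-Weierstrass theorem, each $\theta_j$ is within $\e/2$ of such a function. Now apply \eqref{prod} and \eqref{samp}. \epf

\begin{proposition}\label{glob}
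Let $K\in\cN$, and let $\cO\subset\cP$ be an open set which contains the measures $\frac1{4\pi}Ke^{2u}dv$ of all solutions of \eqref{u}. There is a tame field $\xi$ such that $\av{Q_\xi}_X\ge V(X)$ whenever $\mu_X\notin\cO$ and $N$ is large.
\end{proposition}

\pf We claim that each $\nu\in\cP\setminus\cO$ has a neighborhood $\cO_\nu$ and a tame field $\xi_\nu$ with
\be\label{2V}
\av{Q_{\xi_\nu}}_X\ge2V(X)\quad\text{for }\mu_X\in\cO_\nu\text{ and }N\text{ large}.
\ee
If $\nu$ is not a weak solution, take the vector field of Lemma \ref{nonsol} with $M=3$, and multiply it by $|z_1-z_2|^2$. The resulting field of order $4$ is tame, and \eqref{2V} follows from the second estimate in \eqref{samp} with $T=|z_1-z_2|^2$.

If $\nu$ is a weak solution, then $\nu=\delta_q$ for some $q$, by Proposition \ref{reg}. By \eqref{conf} and \eqref{weak}, $p\cdot\nabla k(q)\le0$ for all $p\in S^2$, so $q$ is a critical point of $K$. Since $K\in\cN$, we have $\D K(q)\neq0$, and Proposition \ref{loc} proves the claim.

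Cover $\cP$ by $\cO$ and finitely many of the sets $\cO_\nu$, and associate the zero field to $\cO$. Let $\{\theta_j\}$ be a subordinate partition of unity, and apply Lemma \ref{patch}. The resulting field $\xi$ is tame. Since $\av{|Q_{\xi_j}|}_X\le CV(X)$, we obtain $\av{Q_\xi}_X\ge(2-C\e)V(X)$ when $\mu_X\notin\cO$ and $N$ is large. It suffices to take $\e\le1/C$. \epf

{\bf Proof of Theorem \ref{t1}.} Clearly (iii) implies (ii). By Lemma \ref{id}, (ii) implies (i), because the measure $\mu^N$ of a solution has a positive density. If (i) holds, apply Proposition \ref{glob} with $\cO=\emptyset$, and regard $\xi$ as a field of sufficiently large order $N$. This gives (iii). \epf

\begin{remark}\label{open}
The field just constructed is tame, so it remains an obstruction for all functions $C^2$ close to $K$. Thus $d(K)>0$ for $K\in\cN\setminus\Imp$. Moreover, $Q_\xi$ is affine in $\log K$, so the functions obstructed by a given field form a convex set in the variable $\log K$. If $K$ is a polynomial with rational coefficients, one may also take $\xi$ to have rational coefficients, by perturbing $s$, the $\eta_\alpha$ and the other polynomials in the construction. After clearing denominators, (iii) is then a polynomial inequality with rational coefficients on $(S^2)^N$. So non-existence for such $K\in\cN$ always has a finite algebraic proof.
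\end{remark}

{\bf Proof of Theorem \ref{t4}.} Here $(\s,k)=(K,0)$, so the kernels of Section 2 are $W'_\xi$ and $Q'_\xi$. For $\nu\in\cP$ let
$$\Gamma(\nu)=\int K\,d\nu\cdot\iint|y-z|^2\,d\nu\,d\nu.$$
This is continuous on $\cP$, and $G(X)=\Gamma(\mu_X)+O(N^{-1})$.

Suppose $u$ is a solution, and let $\nu$ be its normalized area measure. Then $\Gamma(\nu)>0$ by the Gauss-Bonnet theorem. Integrating $Q'_\xi\ge G-\delta$ against $\nu^N$ gives $\delta\ge\Gamma(\nu)$. So the condition fails for small $\delta$.

Conversely, suppose there is no solution, and let $\delta>0$. On the open set $\{\Gamma<\delta/2\}$ we use the zero field. Any other $\nu$ has $S(\nu)>0$ and is not a Dirac mass, so by Proposition \ref{reg} it is not a weak solution. Near such a $\nu$ we use the field of Lemma \ref{nonsol} with $M=1+\max\Gamma$. We obtain a finite open cover $\{\cO_j\}$ of $\cP$ and polynomial fields $\xi_j$ such that
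$$\av{Q'_{\xi_j}}_X\ge\Gamma(\mu_X)-\delta/2\quad\text{for }\mu_X\in\cO_j\text{ and }N\text{ large}.$$
Lemma \ref{patch}, applied to a subordinate partition of unity, gives a polynomial field with $\av{Q'_\xi}_X\ge G(X)-\delta$ for large $N$. \epf

\section{The order of an obstruction}

We return to $K>0$ and $\s=1$. In this section we use the a priori estimate of Chang-Gursky-Yang \cite{CGY}, in the following form (cf.~\cite{A}). {\it If $K_i\to K\in\cN$ in $C^{2,\alpha}$ and $\pi(u_i)=K_i$, then $\{u_i\}$ has a subsequence converging in $C^{4,\alpha}$.}

Let $\mathcal H$ be the Hilbert space of vector fields of Sobolev class $H^3$; it embeds in $C^1$. The {\it defect} of a configuration is
$$\Lambda(X)=\sup\{\av{W_\xi}_X:\|\xi\|_{\mathcal H}\le1\}.$$
The next lemma is a quantitative form of Proposition \ref{reg}.

\begin{lemma}\label{quant}
Let $k=\log K$ range over a bounded subset of $C^3$. There is $\beta>0$ such that, for each $r\in(0,1)$, there is $C_1$ with the following property. If $\e\in(0,1)$ and $X\in F_N$ satisfy
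$$N\ge\e^{-2},\qquad\Lambda(X)\le\e^5,\qquad\sup_x\mu_X(B_r(x))\le\beta,$$
then $d(K)\le C_1\e$.
\end{lemma}

\pf Write $\mu=\mu_X$ and $\rho_p(x)=(|x-p|^2+\e^2)^{1/2}$. Take $\chi=1$ in Lemma \ref{mor}, and let $\beta=1/(16C_0)$. The field $\xi$ of that lemma has $\|\xi\|_{\mathcal H}\le C\e^{-7/2}$, so
$$C\ge\av{W_\xi}_X=2\int a_\xi\,d\mu-4\av{H_\xi}_X\ge\tfrac12I-CI^{1/3}.$$
Therefore
\be\label{I}
\int\rho_p^{-3/2}d\mu\le C\quad\text{for all }p.
\ee
Let $\phi_p=\log\rho_p^2$ and $u(p)=-\int\phi_p\,d\mu$. By \eqref{I}, $\|u\|_{C^1}\le C$ and $\|u\|_{C^j}\le C\e^{3/2-j}$ for $j=2,3$.

Now let $\xi$ be any smooth vector field. Replacing $|x-y|^2$ by $|x-y|^2+\e^2$ in the denominator of $H_\xi$ changes it by at most $C\|\xi\|_{C^1}\e^{3/2}\rho_y(x)^{-3/2}$. The integral of the modified kernel against $\mu\times\mu$ is $-\int\xi u\,d\mu$. So \eqref{I} and \eqref{samp} give
\be\label{app}
\Big|\int\big(\dv\xi+\xi(k+2u)\big)d\mu\Big|\le C\e^5\|\xi\|_{\mathcal H}+C\e^{3/2}\|\xi\|_{C^1}.
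\ee
Let $\tilde\mu$ be the probability measure proportional to $e^{k+2u}dv$. For fixed $p$, solve
$$\D\psi=\Big(\phi_p-\int\phi_p\,d\tilde\mu\Big)e^{k+2u},$$
and put $\xi=e^{-k-2u}\nabla\psi$. The right side is $O(\e^{-1/2})$ in $C^{1/2}$ and $O(\e^{-2})$ in $C^2$. By elliptic estimates, $\|\xi\|_{C^1}\le C\e^{-1/2}$ and $\|\xi\|_{\mathcal H}\le C\e^{-7/2}$. The integrand in \eqref{app} is $\phi_p-\int\phi_p\,d\tilde\mu$, so
\be\label{close}
\Big|\int\phi_p\,d\mu-\int\phi_p\,d\tilde\mu\Big|\le C\e.
\ee

For a continuous function $w$, define
$$\Phi(w)(p)=-2\int\log|p-y|\,Ke^{2w}dv(y)\Big/\int Ke^{2w}dv.$$
Since $\tilde\mu$ has bounded density, \eqref{close} gives $\|u-\Phi(u)\|_{C^0}\le C\e$. On bounded sets, $\Phi$ is Lipschitz from $C^0$ to $C^{1,1/2}$ and from $C^{1,1/2}$ to $C^{3,1/2}$. So the iterates $u_j=\Phi^j(u)$ satisfy $\|u_3-u_2\|_{C^{3,1/2}}\le C\e$. Finally, $1-\D u_3$ is a positive constant times $Ke^{2u_2}$. Hence $Ke^{2(u_2-u_3)}\in\Imp$, and this function is within $C\e$ of $K$ in $C^2$. \epf

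{\bf Proof of Theorem \ref{t2}.} Let $\beta$ be given by Lemma \ref{quant} for a $C^3$ neighborhood of $K_*$. The solutions for $K_*$ form a compact set, possibly empty. So for small $r$ their measures lie in the open set
$$\cO=\{\mu\in\cP:\ \sup_x\mu(\overline{B_r(x)})<\beta\}.$$
By Proposition \ref{glob} and tameness, there are a field $\xi_0$ and a neighborhood $\cV$ of $K_*$ such that, for all $K\in\cV$ and $N\ge N_0$,
\be\label{xi0}
\av{Q_{\xi_0}}_X\ge2V(X)\ \text{ if }\mu_X\notin\cO,\qquad\av{Q_{\xi_0}}_X\ge-CV(X)\ \text{ for all }X.
\ee
Fix $K\in\cV\setminus\Imp$, and write $d=d(K)>0$. Note that $d$ is bounded above on $\cV$. Lemma \ref{quant}, with $\e$ a small multiple of $d$, gives
\be\label{def}
\Lambda(X)\ge cd^5\quad\text{if }\mu_X\in\cO\text{ and }N\ge Cd^{-2}.
\ee

For $x\ne y$, let $R(x,y)\in\mathcal H$ represent the functional $\xi\mapsto W_\xi(x,y)$. Then $R$ is bounded and continuous on $F_2$, and $\Lambda(X)=\|\av R_X\|_{\mathcal H}$. Consider the field of order $6$
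$$\xi_1(\cdot\,;z_1,z_2,z_3,z_4)=|z_3-z_4|^2R(z_1,z_2).$$
Its kernel is $|z_3-z_4|^2\,(R(x,y),R(z_1,z_2))_{\mathcal H}$. By \eqref{samp}, which applies equally to kernels with values in $\mathcal H$,
\be\label{xi1}
\av{Q_{\xi_1}}_X\ge\big(\Lambda(X)^2-C/N\big)V(X).
\ee
Let $\xi=\xi_0+M\xi_1$, where $M$ is a large multiple of $d^{-10}$, and let $N$ be a large multiple of $M$. Then \eqref{xi0}, \eqref{def} and \eqref{xi1} give $\av{Q_\xi}_X\ge V(X)$, both for $\mu_X\in\cO$ and for $\mu_X\notin\cO$. \epf

The lower bound comes from the complex solutions which appear when $K$ crosses the wall of the existence region.

\medskip

{\bf Proof of Theorem \ref{t3}.} Suppose \eqref{u} has a complex solution with $|\mathrm{Im}\,u|<\pi/4N$. By Lemma \ref{id}, every $Q_\xi$ of order $N$ integrates to zero against the density
$$\mathrm{Re}\prod_{i=1}^NK(x_i)e^{2u(x_i)},$$
which is positive. So $K$ has no obstruction of order $N$, and hence none of lower order. It suffices to find an open subset of $\cN\setminus\Imp$ on which such complex solutions exist.

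We first join the complement of $\Imp$ to its interior by a path in $\cN$. The function $K_0=2+x_3$ is not in $\Imp$, by \eqref{kw}. By \cite{KW2}, it is the curvature of some metric on $S^2$. By uniformization, $K_0\circ\psi=\pi(u)$ for some $u$ and some diffeomorphism $\psi$. We may take $\psi$ orientation preserving, and then it is isotopic to the identity \cite{Sm}. The isotopy gives a path in $\cN$, since the only critical points along it are two non-degenerate extrema.

After a small smooth perturbation of $u$, the linearized operator $\D+2(1-\D u)$ is invertible (cf.~\cite{KW2}, \cite{A}). Indeed, a non-zero element $f$ of its kernel changes sign, so $f^2$ is not constant. Perturb $1-\D u$ by a small multiple of $f^2$ minus its mean. This induces a non-zero quadratic form on the kernel, and so lowers its dimension; now repeat. We obtain a polygonal path $K_t$ in $\cN$ from $K_0$ to an interior point of $\Imp$.

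Consider the real analytic map
$$\Psi(t,u)=\D u-1+K_te^{2u},\qquad u\in C^{4,\alpha},$$
on each edge of the path. Its zero set is compact. So a finite-dimensional space of smooth variations of $K_t$ spans the cokernel of $\Psi_u$ at every zero. By Sard's theorem, after adding a small fixed smooth function to $K_t$, we may assume that $0$ is a regular value of $\Psi$ on each edge, and that the vertices are regular values of $\pi$. The initial point still lies outside $\Imp$, by Remark \ref{open}, and the final point still lies inside.

Let $t_0$ be the first time at which $K_t\in\Imp$. Then $K_{t_0}$ is not a regular value, so it is not a vertex. The zero set of $\Psi$ is a real analytic curve. Parametrize it as $(t(s),u(s))$ near a point with $t(0)=t_0$.

We claim that $t(s)$ is not constant. Otherwise the whole component lies in $\{t=t_0\}$, and is a circle. Along it, the kernel of the self-adjoint operator $\Psi_u$ is spanned by $u'(s)$. The surjectivity of $D\Psi$ then means that
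$$\int\dot K_{t_0}\,e^{2u(s)}u'(s)\,dv=\frac12\frac d{ds}\int\dot K_{t_0}\,e^{2u(s)}dv$$
never vanishes, which is impossible on a circle.

The parametrization extends holomorphically to small complex $s$. By the open mapping theorem, there are arbitrarily small $s$ for which $t(s)$ is real, $t(s)<t_0$ and $t'(s)\ne0$. For such $s$ we have $K_{t(s)}\notin\Imp$, while $u(s)$ is a complex solution with $|\mathrm{Im}\,u(s)|<\pi/4N$. The kernel of $D\Psi$ there is spanned by $(t'(s),u'(s))$, so $\Psi_u$ is invertible. Hence the complex solution persists for all $K$ near $K_{t(s)}$. By Remark \ref{open}, these $K$ are not in $\Imp$. \epf

\section{Obstructions of order two}

We conclude with two examples in which the field can be written down. Throughout, $\z$ is a stereographic coordinate. The first is the obstruction found by Chen-Li \cite{CL2} with the method of moving spheres. No symmetry is needed in the argument below.

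\begin{proposition}
Let $B=\{|\z|<1\}$, and let $Y$ be the dilation field $Y(\z)=\z$. Suppose that $K\ge0$ and $Y(K)\le0$ in $B$, and that $K\le0$ outside $B$. Then $K\notin\Imp$.
\end{proposition}

\pf Suppose $u$ is a solution, and let $\nu=e^{2u}dv$. Since $K=0$ on $\partial B$, the field $\xi$ equal to $KY$ in $B$ and to $0$ elsewhere is Lipschitz. As in the derivation of \eqref{plane},
$$\dv Y(x)-4\,\frac{Y(x)\cdot(x-y)}{|x-y|^2}=2\,\frac{|\z_y|^2-|\z_x|^2}{|\z_x-\z_y|^2}.$$
So Lemma \ref{id}, with $(\s,k)=(K,0)$, reads
$$4\pi\int_BY(K)\,d\nu+2\int_{x\in B}\int_{y\in S^2}K(x)K(y)\,\frac{|\z_y|^2-|\z_x|^2}{|\z_x-\z_y|^2}\,d\nu\,d\nu=0.$$
The part of the double integral over $B\times B$ vanishes by antisymmetry, and the rest is non-positive. The first term is negative, because $K$ is positive somewhere in $B$ and vanishes on $\partial B$. This is a contradiction. \epf

The second example shows that order two goes beyond \eqref{kw} for positive functions as well.

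\begin{proposition}
Let $f$ be a Morse function with exactly two critical points. Then $K=e^{tf}$ has an obstruction of order two for all large $t$.
\end{proposition}

\pf Choose $\z$ so that the maximum of $f$ is at $0$ and the minimum at $\infty$. By a partition of unity, there is a vector field $\xi$ with $\xi f>0$ away from these points, such that $\xi=-\z$ near $0$ and $\xi=-2\z$ near $\infty$. Write
$$W_\xi(x,y)=t\big(\xi f(x)+\xi f(y)\big)+D(x,y),$$
where $D$ is bounded and independent of $t$. By \eqref{plane}, $D=0$ if $x$ and $y$ are both near $0$ or both near $\infty$, and $D\to2$ as $(x,y)\to(0,\infty)$. So $D\ge0$ when both points lie in a small neighborhood of $\{0,\infty\}$. For all other pairs, $\xi f(x)+\xi f(y)\ge c>0$. Hence, for large $t$, the kernel $W_\xi$ is non-negative, and positive on an open set. \epf

A conformal field $Y$ with $Y(f)\ge0$ must vanish at both critical points, since these are non-degenerate. Thus $Y=\lambda\z$ and $Y(f)=2\,\mathrm{Re}(\lambda\z\,\partial_\z f)$. If some level curve of $f$ bends enough that $\z\,\partial_\z f$ takes every direction along it, then $\lambda=0$. For such $f$, the functions $e^{tf}$ pass the classical test \eqref{kw} for every $t>0$.

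\begin{thebibliography}{99}

\bibitem{A} M. T. Anderson, The Nirenberg problem of prescribed Gauss curvature on $S^2$, Comment. Math. Helv. 96 (2021), 215--274.

\bibitem{BE} J.-P. Bourguignon and J.-P. Ezin, Scalar curvature functions in a conformal class of metrics and conformal transformations, Trans. Amer. Math. Soc. 301 (1987), 723--736.

\bibitem{CLMP} E. Caglioti, P.-L. Lions, C. Marchioro and M. Pulvirenti, A special class of stationary flows for two-dimensional Euler equations: a statistical mechanics description, Comm. Math. Phys. 143 (1992), 501--525.

\bibitem{CLiu} K.-C. Chang and J.-Q. Liu, On Nirenberg's problem, Internat. J. Math. 4 (1993), 35--58.

\bibitem{CGY} S.-Y. A. Chang, M. Gursky and P. Yang, The scalar curvature equation on 2- and 3-spheres, Calc. Var. Partial Differential Equations 1 (1993), 205--229.

\bibitem{CY1} S.-Y. A. Chang and P. Yang, Prescribing Gaussian curvature on $S^2$, Acta Math. 159 (1987), 215--259.

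\bibitem{CY2} S.-Y. A. Chang and P. Yang, Conformal deformation of metrics on $S^2$, J. Differential Geom. 27 (1988), 259--296.

\bibitem{CK} S. Chanillo and M. Kiessling, Surfaces with prescribed Gauss curvature, Duke Math. J. 105 (2000), 309--353.

\bibitem{CL1} W. Chen and C. Li, A note on the Kazdan-Warner type conditions, J. Differential Geom. 41 (1995), 259--268.

\bibitem{CL2} W. Chen and C. Li, A necessary and sufficient condition for the Nirenberg problem, Comm. Pure Appl. Math. 48 (1995), 657--667.

\bibitem{CE} G. Cort\'es, M. Esteban-Casadevall, Y. Feng, J. Henkel, E. Hirst, T. Schettini Gherardini and A. G. Stapleton, A machine learning approach to the Nirenberg problem, arXiv:2602.12368.

\bibitem{D} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991), 553--586.

\bibitem{DF} P. Diaconis and D. Freedman, Finite exchangeable sequences, Ann. Probab. 8 (1980), 745--764.

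\bibitem{H} Z.-C. Han, Prescribing Gaussian curvature on $S^2$, Duke Math. J. 61 (1990), 679--703.

\bibitem{HL} Z.-C. Han and Y. Y. Li, A note on the Kazdan-Warner type condition, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 283--292.

\bibitem{KW1} J. Kazdan and F. Warner, Curvature functions for compact 2-manifolds, Ann. of Math. 99 (1974), 14--47.

\bibitem{KW2} J. Kazdan and F. Warner, Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures, Ann. of Math. 101 (1975), 317--331.

\bibitem{Ki} M. Kiessling, Statistical mechanics of classical particles with logarithmic interactions, Comm. Pure Appl. Math. 46 (1993), 27--56.

\bibitem{La} J. B. Lasserre, Global optimization with polynomials and the problem of moments, SIAM J. Optim. 11 (2001), 796--817.

\bibitem{M} J. Moser, On a nonlinear problem in differential geometry, in: Dynamical Systems (M. Peixoto, ed.), Academic Press, 1973, 273--280.

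\bibitem{Pl} D. Platt, Non-uniqueness and symmetries for the Nirenberg problem using computer assistance, arXiv:2603.29544.

\bibitem{Po} G. P\'olya, \"Uber positive Darstellung von Polynomen, Vierteljschr. Naturforsch. Ges. Z\"urich 73 (1928), 141--145.

\bibitem{SS} T. Senba and T. Suzuki, Weak solutions to a parabolic-elliptic system of chemotaxis, J. Funct. Anal. 191 (2002), 17--51.

\bibitem{Sm} S. Smale, Diffeomorphisms of the 2-sphere, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem{St} M. Struwe, A flow approach to Nirenberg's problem, Duke Math. J. 128 (2005), 19--64.

\bibitem{XY} X. Xu and P. Yang, Remarks on prescribing Gauss curvature, Trans. Amer. Math. Soc. 336 (1993), 831--840.

\end{thebibliography}

\end{document}
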